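# The Langlands–Rapoport formula and zeta functions for arbitrary cocharacter data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple, simply connected group over a totally real field $F$, compact at infinity, and let $\mu$ be any cocharacter. When $[F:\mathbb Q]$ is large, we attach to almost every inert prime a Hecke tower of varieties over its residue field, and we prove that the points of this tower satisfy the Langlands–Rapoport formula. We deduce Kottwitz's formula for the Euler–Poincaré part of its cohomology at an auxiliary place. For sufficiently divisible $\mu$, we show that the zeta function of the $\mu$-ordinary locus is the Ihara zeta function of an arithmetic quotient of the building. No Shimura datum for $G$ is needed, and the results apply to $G_2$, $F_4$ and $E_8$.

## 1. Introduction

This paper relates automorphic forms to varieties in characteristic $p$ in situations where no Shimura variety exists. Following Goldring–Koskivirta [GK], Imai–Koskivirta [IK] studied mod $p$ automorphic forms on the stack $G\text{-Zip}^\mu$ of an arbitrary cocharacter datum. That theory reaches automorphic representations through the map from the special fiber of a Shimura variety to $G\text{-Zip}^\mu$, hence only for minuscule $\mu$. For other cocharacters, the complex candidates are the Griffiths–Schmid manifolds, which are in general not algebraic [GRT]. The groups $G_2$, $F_4$, $E_8$ have no nonzero minuscule cocharacter.

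Two formulas tie the special fiber of a Shimura variety to automorphic forms. The formula of Langlands–Rapoport [LR] describes its points by motives. The formula of Kottwitz describes Frobenius on its cohomology by Satake parameters. See [Ko92], [Ki17], [KSZ] for results on both. Over function fields, moduli of shtukas allow such point counts without the minuscule condition (see [NN], [HK]). We address the following.

**Question.** Over a number field, are there varieties satisfying these formulas for an arbitrary cocharacter?

Let $F$ be a totally real field of degree $f$. Let $G$ be an absolutely almost simple, simply connected $F$-group such that $G(F\otimes\mathbb R)$ is compact. Let $p$ be an odd prime inert in $F$, and put $\mathfrak p=p\mathcal O_F$, $q=p^f$ and $k=\overline{\mathbb F}_q$. Let $\mathcal G$ be a reductive model of $G$ over $\mathcal O=\mathcal O_{F_\mathfrak p}$, and let $\mu\colon\mathbb G_{m,\mathcal O}\to\mathcal G$ be a dominant cocharacter. We work under Assumption 4.1. It holds if $p$ lies outside a finite set depending on $G$ and
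$$f\ \ge\ m\langle2\rho,\mu\rangle,$$
where $m$ depends only on the root system. For $E_8$ and its highest coroot, $f\ge12$ suffices.

Write $\mathbb A$ for the finite adeles of $F$ and $\mathbb A^p$ for those away from $p$. A *$G$-motive* is a tensor functor $x$ from $\operatorname{Rep}(G)$ to motives over $k$ of weight zero with coefficients in $F$. It is *positive* if its real realizations are trivial torsors. It has an automorphism group $I_x$ over $F$ and a crystalline Frobenius $b_x\sigma$, hence an affine Deligne–Lusztig set $X_\mu(b_x)$ (see Section 2).

**Theorem 1** (Theorem 4.3). *There is a tower $(S_{\mu,K})_K$ of quasi-projective varieties over $\mathbb F_q$, with finite étale transition maps and an action of $G(\mathbb A^p)$, and an equivariant bijection*
$$\varprojlim_K S_{\mu,K}(k)\ \simeq\ \bigsqcup_x I_x(F)\backslash\bigl(X_\mu(b_x)\times G(\mathbb A^p)\bigr).$$
*Here $x$ runs over the isomorphism classes of positive $G$-motives, and Frobenius acts by $b_x\sigma$. The perfection of $S_{\mu,K}\otimes k$ maps onto $\mathcal G_{\mathbb F_q}\text{-}\mathrm{Zip}^{\mu^{-1}}$.*

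We next compute the cohomology. Let $\mathcal A_\xi=\bigoplus m(\pi)\pi$ be the space of algebraic modular forms of weight $\xi$ in the sense of [Gr99]. Fix a finite place $v\neq\mathfrak p$, and let $\mathrm{EP}_v$ denote the alternating sum of parahoric invariants at $v$. If $G_{F_v}$ is isotropic, the only irreducible unitary representations with $\mathrm{EP}_v\neq0$ are the trivial and the Steinberg representation.

When $\mathcal G$ is split, let $IH_\mu$ be the sum of the virtual representations $H^*_c(S_\lambda,\xi)$ for $\lambda\le\mu$, weighted by the stalks of the Satake sheaf of $\mu$ (see Section 5.1). Let $r_\mu$ be the representation of $\widehat G$ of highest weight $\mu$.

**Theorem 2** (Corollary 5.2). *Assume that $\mathcal G$ is split. As virtual representations of $G(\mathbb A^{p,v})\times\mathrm{Fr}^{\mathbb Z}$,*
$$\mathrm{EP}_v(IH_\mu)=\sum_\pi m(\pi)\,\mathrm{EP}_v(\pi_v)\ \pi^{p,v}\boxtimes q^{\langle\rho,\mu\rangle}r_\mu(s_\pi),$$
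*where $\pi$ runs over the constituents of $\mathcal A_\xi$ unramified at $\mathfrak p$, and $s_\pi$ is the Satake parameter of $\pi_\mathfrak p$.*

Theorem 5.1 gives the underlying trace identity, also for nonsplit $\mathcal G$. On the $\mu$-ordinary locus $S^{\mathrm{ord}}_{\mu,K}$ we obtain an exact result with no auxiliary place. Let $L\subset\mathcal G$ be the centralizer of $\mu$, let $J$ be the parahoric subgroup defined by $\mu$, and put $U_\mu=[J\mu(p)J]$. Write $\mathcal A$ for the forms of trivial weight.

**Theorem 3** (Theorem 6.1). *Assume that $\mu$ is divisible by the order of the automorphism group of the root system. Then $S^{\mathrm{ord}}_{\mu,K}(k)$ is Hecke-equivariantly identified with the set of periodic points of the translation by $\mu(p)$ on $G(F)\backslash G(\mathbb A)/L(\mathcal O)K$, and Frobenius corresponds to this translation. One has*
$$Z(S^{\mathrm{ord}}_{\mu,K},t)=\det\bigl(1-tU_\mu\mid\mathcal A^{JK}\bigr)^{-1}.$$

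The prototypes of Theorem 3 are Ihara's work on modular curves [Ih] and Deligne's description of ordinary abelian varieties [De69]. For zeta functions of buildings of higher rank, see [DKM].

We explain the construction. The group $G$ is the stabilizer of tensors in a representation $V$. We would like to parametrize abelian varieties $A$ modeled on $V$ together with such tensors, but $A^{\otimes a}$ has no evident meaning.

Abelian schemes with an action of a CM field can be tensored when their signatures have disjoint supports. This device goes back to [De79, §2.3]. In characteristic $p$, isogenies can change the signature, as exploited by Helm [He] and Xiao–Zhu [XZ]. We combine the two: suitable Frobenius twists of $A$ are isogenous to $A$ and have disjoint supports. Thus $A^{\otimes a}$ exists, and tensors become homomorphisms of abelian schemes. The point count then follows the method of Langlands and Kottwitz, with Euler–Poincaré functions used as in [Ko88].

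We rely on two recent preprints on Hodge classes, quoted in Theorem 2.1. We do not prove that $S_{\mu,K}$ is smooth, nor compactify it, nor compute the endoscopic part of its cohomology.

Section 2 collects facts on motives, and Section 3 constructs tensor powers of abelian schemes. Theorems 1, 2 and 3 are proved in Sections 4, 5 and 6. Section 7 contains two examples.

## 2. Preliminaries on motives over finite fields

### 2.1. Notation

We keep the notation of the introduction and add the following.

- A variety is a reduced, separated scheme of finite type over a field.
- Fix a $p$-adic place of $\overline{\mathbb Q}\subset\mathbb C$ with residue field $k$. Put $W=W(k)$ and $\breve F=W[1/p]$. Let $W_0\subset W$ be the strict henselization of $\mathbb Z_{(p)}$, viewed inside $\overline{\mathbb Q}$.
- Let $\sigma_p$ be the Frobenius of $W$ and $\sigma=\sigma_p^f$. Fix $\tau_0\colon F\to\breve F$. The embeddings of $F$ are the $\tau_j=\sigma_p^{-j}\tau_0$ for $j\in\mathbb Z/f$.
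- For $b\in G(\breve F)$, put $X_\mu(b)=\{g\in G(\breve F)/\mathcal G(W)\mid g^{-1}b\sigma(g)\in\mathcal G(W)\mu(p)\mathcal G(W)\}$. The operator $b\sigma$ acts on this set.
- Let $\gamma$ be a semisimple $F_\mathfrak p$-point of a linear group. Write $\nu_\gamma$ for the fractional cocharacter that grades each representation by the valuations of the eigenvalues of $\gamma$. It factors through the Zariski closure of $\gamma^{\mathbb Z}$.

We use the following standard facts. Connected reductive groups have trivial $H^1$ over $\breve F$. One has $H^1(F_w,G)=1$ for finite $w$, and $H^1(F,G)\simeq\prod_{w\mid\infty}H^1(F_w,G)$. For a compact real group $H$, the set $H^1(\mathbb R,H)$ consists of the conjugacy classes of elements of $H(\mathbb R)$ of square one [Se, III.4.5]. Consequently:

(2.1) *An inclusion of compact real groups induces a map with trivial kernel on $H^1$.*

### 2.2. Motives with coefficients in $F$

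**Theorem 2.1.**

1. ([OA1]) *Every rational Hodge class on a complex abelian variety of CM type is algebraic.*
2. ([OA2]) *Let $A$ be an abelian variety over $\overline{\mathbb Q}$ with good reduction. Every rational Hodge class on $A$ specializes to the class of a single rational algebraic cycle on the reduction, simultaneously in crystalline cohomology and in $\ell$-adic cohomology for all $\ell\ne p$.*

By Milne ([Mi99, Theorem 7.1] and [Mi02, Theorems 2.1 and 3.3]), the first assertion implies the Tate conjecture and the Hodge standard conjecture for abelian varieties over $k$. Let $\mathrm{Mot}$ be the category of numerical motives over $k$ generated by abelian varieties. It therefore has the following properties (see [Mi94, §2] and [Mi02, §§2–3]).

- **(M1)** It is a semisimple Tannakian category over $\mathbb Q$, with adelic étale and crystalline realizations. For sufficiently divisible $r$, each object has a semisimple Frobenius automorphism $\pi_r$ relative to $\mathbb F_{q^r}$. For a fiber functor $\omega$ over a field $C$, the space $\operatorname{Hom}(X,Y)\otimes C$ consists of the maps $\omega X\to\omega Y$ commuting with $\pi_r$ for sufficiently divisible $r$.
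- **(M2)** The functor $h^1$ is an anti-equivalence from abelian varieties up to isogeny onto motives of weight one with slopes in $[0,1]$.
- **(M3)** There is a polarization on $\mathrm{Mot}$ for which the forms defined by ample divisors are positive. On motives of weight zero, there is a real fiber functor taking positive forms to positive definite ones.

Let $\mathcal M$ be the $F$-linear Tannakian category of motives of weight zero with an action of $F$. It has a realization $\omega^p$ in $\mathbb A^p$-modules. By (M3), it has a fiber functor $\omega_w$ over $F_w$ for each real place $w$. Let $\omega_\mathfrak p$ be the $\tau_0$-component of the crystalline realization. It is a fiber functor over $\breve F$, and it carries the $\sigma$-linear operator $\Phi=\varphi^f$, where $\varphi$ is the crystalline Frobenius.

### 2.3. $G$-motives

Let $H$ be a connected reductive $F$-group, compact at infinity. An *$H$-motive* is an exact $F$-linear tensor functor $x\colon\operatorname{Rep}(H)\to\mathcal M$, or equivalently an $H$-torsor in $\mathcal M$. It is *positive* if the torsor defined by $\omega_w\circ x$ is trivial for all real $w$. An $H$-torsor over $F$ defines a *constant* $H$-motive. We write $\mathbf 1$ for the trivial one.

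Let $I_x$ be the $F$-group of automorphisms of $x$. If $x$ is positive, then $I_x$ is compact at infinity, so its $F$-points are semisimple. For sufficiently divisible $r$, the element $\pi_r\in I_x(F)$ generates a dense subgroup of a central torus $Z_x$ independent of $r$. The Newton cocharacter of $\Phi$ is $\nu_x=\frac1r\nu_{\pi_r}$.

By (M1), for a fiber functor $\omega$ over $C$, the group $I_x\otimes C$ is the centralizer of $Z_x$ in $\operatorname{Aut}(\omega\circ x)$. Moreover, $I_x(F_\mathfrak p)$ consists of the elements of $I_x(\breve F)$ that commute with $\Phi$.

**Lemma 2.2.** *Any $F$-subgroup $D\subset I_x$ through which $\nu_x$ factors contains $Z_x$. If $\nu_x=0$, then $x$ is constant. A positive $G$-motive with $\nu_x=0$ is isomorphic to $\mathbf 1$.*

*Proof.* The eigenvalues of $\pi_r$ have absolute value one at every place not above $p$. Since $\mathfrak p$ is the only prime of $F$ above $p$, the characters of $Z_x/(D\cap Z_x)$ take values at $\pi_r$ of absolute value one at all places. By Kronecker's theorem, the image of $\pi_r$ in this torus has finite order. Hence the torus is trivial. The second assertion follows from (M1), and the third from the Hasse principle. ∎

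For a $G$-motive $x$, both $\omega^p\circ x$ and $\omega_\mathfrak p\circ x$ can be trivialized. In the first case, one uses Lang's theorem at almost all places. Trivializations give an embedding $I_x(F)\subset G(\breve F)\times G(\mathbb A^p)$ and an element $b_x$ with $\Phi=b_x\sigma$.

### 2.4. Twisting by tori

Let $T\subset I_x$ be a torus and $\theta$ a $T$-motive. Denote by $x*\theta$ the contracted product $\theta\times^Tx$ of torsors in $\mathcal M$. The following properties are formal.

- Each realization of $x*\theta$ is the twist of the realization of $x$ by that of $\theta$. In particular, $x*\theta$ is positive if $x$ and $\theta$ are, and $\nu_{x*\theta}=\nu_x+\nu_\theta$.
- The centralizers of $T$ in $I_x$ and in $I_{x*\theta}$ are identified.
- One has $(x*\theta)*\theta^{-1}\simeq x$.

**Lemma 2.3.** *Let $T$ be an $F$-torus, compact at infinity, and let $b\in T(\breve F)$. There is a positive $T$-motive $\theta$ whose Newton cocharacter is that of $b\sigma$.*

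*Proof.* By [Ko85, §2], this Newton cocharacter is the average of some $\lambda\in X_*(T)$ under the Galois group of $F_\mathfrak p$. View $\lambda$ as a cocharacter of $\mathbf T=\operatorname{Res}_{F/\mathbb Q}T$ supported at $\tau_0$. Since $\mathbf T(\mathbb R)$ is compact, $z\mapsto\lambda(z/\bar z)$ gives every representation of $\mathbf T$ a polarizable Hodge structure of weight zero and of CM type. By Theorem 2.1(1), these Hodge structures define motives over $\overline{\mathbb Q}$, which we reduce to $k$.

An $F$-representation of $T$ is a representation of $\mathbf T$ with an $F$-action, so we obtain a $T$-motive $\theta$. By the Shimura–Taniyama formula, the Newton cocharacter of $\varphi$ is, up to sign, the average of $\lambda$ under the Galois group of $\mathbb Q_p$. Taking the $\tau_0$-component and multiplying by $f$, we see that $\theta$ or $\theta^{-1}$ has the required Newton cocharacter. Finally, $H^1(F,T)\to\prod_{w\mid\infty}H^1(F_w,T)$ is surjective, so a constant twist makes $\theta$ positive. ∎

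## 3. Tensor products of abelian schemes

### 3.1. Unitary abelian schemes

Let $\varpi$ be a root of $X^2-X+p$. Put $E_0=\mathbb Q(\varpi)$, $E=F\otimes E_0$ and $u=(\varpi)$, so that $p=u\bar u$ splits in $E_0$. Fix an elliptic curve $A_0$ over $W_0$ with an action of $\mathcal O_{E_0}$ such that $A_0[u^\infty]$ is étale.

A *unitary abelian scheme* over a $W_0$-scheme is an abelian scheme $A$ up to prime-to-$p$ isogeny, with an action of $\mathcal O_{E,(p)}$ and a prime-to-$p$ polarization inducing complex conjugation on $E$. Its *signature* is $(r_j)_{j\in\mathbb Z/f}$, where $r_j$ is the rank of the $(u,\tau_j)$-component of $\operatorname{Lie}A$. Its *support* is $\{j\mid r_j\ne0\}$. With a fixed signature and a neat level structure away from $p$, these objects have a smooth quasi-projective moduli scheme over $W_0$ (see [Ko92, §5]).

Over $k$, let $\bigoplus_j\mathbb D_j$ be the contravariant Dieudonné module of $A[u^\infty]$, decomposed according to the $\tau_j$. Put $\Lambda(A)=\mathbb D_0$ and $\Lambda^j=\varphi^j\mathbb D_j$. We get a chain
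$$\Lambda(A)=\Lambda^0\supset\Lambda^1\supset\dots\supset\Lambda^f=\Phi\Lambda(A),\qquad\Lambda^{j-1}/\Lambda^j\simeq k^{r_j}.\tag{3.1}$$
Conversely, such a chain defines a Dieudonné lattice in the $u$-part of the isocrystal. Its dual defines one in the $\bar u$-part. Hence, within a polarized isogeny class with $E$-action, unitary abelian varieties correspond to chains (3.1).

Following [KR], put $\mathsf M(A)=\operatorname{Hom}_{E_0}(h^1(A_0),h^1(A))$, either as a motive or in any realization. It has weight zero, and the polarizations give it an $E$-hermitian form.

### 3.2. Disjoint supports

**Proposition 3.1.** *Let $X$ be a smooth $W_0$-scheme of finite type. Let $A_1,\dots,A_a$ be unitary abelian schemes over $X$ with pairwise disjoint supports. There is a polarized abelian scheme $B$ over $X$, with an action of $E$ up to isogeny, and isomorphisms*
$$\mathsf M(B)\simeq\mathsf M(A_1)\otimes_E\dots\otimes_E\mathsf M(A_a)\tag{3.2}$$
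*of étale sheaves and of crystals up to isogeny on $X_k$. At each $k$-point, they are the realizations of one isomorphism of hermitian motives.*

*Proof.* Over $X_{\mathbb C}$, the $(u,\tau_j)$-component of $\mathsf M(A_i)$ has Hodge types $(0,0)$ and $(1,-1)$. The latter has multiplicity $r_j(A_i)$. Since the supports are disjoint, each $u$-component of the tensor product again has only these two types. The $u$-component of $H^1(A_0)$ has type $(0,1)$. Therefore
$$\mathsf M(A_1)\otimes_E\dots\otimes_E\mathsf M(A_a)\otimes_{E_0}H^1(A_0)$$
is a polarized variation of Hodge structure of type $\{(1,0),(0,1)\}$. Representatives of the $A_i$ provide a lattice in it. By [De71, 4.4.3], it is the $H^1$ of an abelian scheme $B$ over $X_{\mathbb C}$.

Choose a finite étale Galois covering $X'\to X$ trivializing this lattice modulo an integer $\ge3$ prime to $p$. The isomorphism (3.2) is an absolute Hodge class on each fiber [De82, 2.11]. Hence the classifying map from $X'_{\mathbb C}$ to the Siegel moduli scheme commutes with $\operatorname{Aut}(\mathbb C/W_0)$. It follows that $B$, its additional structures, and the étale and de Rham realizations of (3.2) descend to $X'[1/p]$, and then to $X[1/p]$ (compare [Ki10, §2.2]).

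By (3.2), the $\ell$-adic Tate module of $B$ extends to a lisse sheaf on $X$. By the Néron–Ogg–Shafarevich criterion, $B$ extends over the generic points of $X_k$. On a smooth scheme over an absolutely unramified discrete valuation ring, an abelian scheme extends across closed subsets of the special fiber that have codimension $\ge2$ in the scheme [VZ]. So $B$ extends to $X$. Its endomorphisms and polarization extend by normality.

The de Rham realization of (3.2) is horizontal. It and its inverse become integral after multiplication by a power of $p$, so it defines an isogeny of crystals. Each $k$-point of $X$ lifts to a $W_0$-point, where Theorem 2.1(2) applies. It gives a morphism of motives realizing (3.2). That this morphism is an $E$-linear isometry can be checked in the étale realization. ∎

### 3.3. Tensor powers in characteristic $p$

Fix integers $e\ge0$ and $m\geq 2$ with $2em\le f$. Let $A_*$ be a unitary abelian variety over $k$ of rank one over $E$, with support $\{1,\dots,e\}$. One obtains it by reducing a CM abelian variety. Put
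$$\mathsf N(A)=\operatorname{Hom}_E(h^1(A_*),h^1(A)).$$
Choose a generator of $\Lambda(A_*)$ on which $\Phi$ acts by $p^e$. The $(u,\tau_0)$-component of the crystalline realization of $\mathsf N(A)$ is then $(\Lambda(A)[1/p],\,p^{-e}\Phi)$.

**Corollary 3.2.** *Let $\mathscr S$ be a moduli scheme over $k$ of unitary abelian schemes with support in $\{1,\dots,2e\}$, and let $A$ be its universal object. For $1\le a\le m$, there are polarized abelian schemes $A^{[a]}$ over $\mathscr S$ and $A_*^{[a]}$ over $k$ such that*
$$\mathsf N(A)^{\otimes a}\simeq\operatorname{Hom}_E\bigl(h^1(A_*^{[a]}),h^1(A^{[a]})\bigr)$$
*in the sense of Proposition 3.1. In particular, for $y\in\mathscr S(k)$, morphisms from the unit object to $\mathsf N(A_y)^{\otimes a}$ are the $E$-linear quasi-homomorphisms $A_y^{[a]}\to A_*^{[a]}$.*

*Proof.* A Frobenius twist shifts the support by one. Since $2ea\le f$, the twists $A^{(p^{2ej})}$ for $0\le j<a$ have pairwise disjoint supports. They define a map from $\mathscr S$ to a product of $a$ smooth moduli schemes over $W_0$. Let $A^{[a]}$ be the pullback of the abelian scheme that Proposition 3.1 provides on this product. Define $A_*^{[a]}$ in the same way.

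The relative Frobenius isogenies identify $\mathsf M(A^{(p^{2ej})})$ with $\mathsf M(A)$, and likewise for $A_*$. They scale the forms by the same factor in both cases. This proves the first assertion, and the second follows from (M2). ∎

## 4. The tower $S_\mu$

### 4.1. Tensors

**Assumption 4.1.** We are given a faithful $F$-representation $V$ of $G$, a finite family $s=(s_i)$ with $s_i\in V^{\otimes m_i}$ and $1\le m_i\le m$, and an $\mathcal O$-lattice $V_{\mathcal O}\subset V\otimes F_\mathfrak p$, such that:

- **(A)** The stabilizer of $s$ is $G$, and $s_1\in V^{\otimes2}$ is symmetric and totally positive definite.
- **(B)** The $s_i$ are integral, $s_1$ is perfect, the stabilizer of $s$ in $\mathrm{GL}(V_{\mathcal O})$ is $\mathcal G$, and the orbit map $\mathrm{GL}(V_{\mathcal O})/\mathcal G\to\bigoplus_iV_{\mathcal O}^{\otimes m_i}$ is an immersion.
- **(C)** The weights of $\mu$ on $V$ lie in $[-e,e]$, and $2em\le f$.

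For example, let $V\subset F[G]$ be the $F$-form of the span of the matrix coefficients of the fundamental representations. It has a totally positive invariant form, by weak approximation. By [De82, 3.1], $G$ is the stabilizer of its invariants in the $V^{\otimes a}$ with $a\le m$, for some $m$ depending only on the root system. Condition (B) holds for almost all $p$, by spreading out. Finally, we can take $e=\langle\rho,\mu\rangle$. This gives the sufficient condition stated in the introduction.

### 4.2. Points

Let $r_j$, for $1\le j\le f$, be the number of weights $i$ of $\mu$ on $V$, counted with multiplicity, such that $e+i\ge j$. The form $s_1$ makes $V\otimes_FE$ a hermitian space. Denote its unitary group by $G'$.

Let $\mathscr S_\infty$ be the scheme over $k$ classifying pairs $(A,\eta)$. Here $A$ is unitary of signature $(r_j)$, and $\eta$ is an isometry from $V\otimes_FE\otimes_F\mathbb A^p$ to the étale realization of $\mathsf N(A)$. It is the limit of its quotients $\mathscr S_{K'}$ by neat compact open subgroups $K'\subset G'(\mathbb A^p)$.

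Let $\Sigma\subset\mathscr S_\infty(k)$ be the set of pairs satisfying the following conditions.

- **(a)** Each $\eta(s_i)$ is the realization of a morphism $t_i$ from the unit object to $\mathsf N(A)^{\otimes m_i}$.
- **(b)** There is an isomorphism $V_{\mathcal O}\otimes W\simeq\Lambda(A)$ taking $s$ to the crystalline realization of $t$. Under it, $p^{-e}\Phi=b\sigma$ with $b\in\mathcal G(W)\mu(p)\mathcal G(W)$.

The set $\Sigma$ is stable under $G(\mathbb A^p)$.

**Proposition 4.2.** *There is a $G(\mathbb A^p)$-equivariant bijection*
$$\Sigma\simeq\bigsqcup_xI_x(F)\backslash\bigl(X_\mu(b_x)\times G(\mathbb A^p)\bigr),$$
*where $x$ runs over the isomorphism classes of positive $G$-motives.*

*Proof.* The right-hand side classifies triples $(x,\Lambda,\eta)$. Here $\eta$ trivializes $\omega^p\circ x$, and $\Lambda\subset\omega_\mathfrak p(x(V))$ is the lattice defined by a point of $X_\mu(b_x)$.

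Let $(A,\eta)\in\Sigma$. The hermitian form and $t_1$ together define a conjugate-linear automorphism $\iota$ of $\mathsf N(A)$. Under $\eta$, it is the conjugation of $V\otimes_FE$. Hence $\iota^2=1$, and $\iota$ fixes the $t_i$. The fixed part $X=\mathsf N(A)^\iota$ lies in $\mathcal M$, and the étale realization of $(X,t)$ is isomorphic to $(V,s)$. So the isomorphisms from $(V,s)$ to $(X,t)$ form a $G$-torsor $x$ in $\mathcal M$.

By (M3), the real realizations of $t_1$ are positive definite. Thus $x$ is positive, by (2.1) applied to $G\subset\mathrm O(V)$. We obtain the triple $(x,\Lambda(A),\eta)$.

Conversely, let $(x,\Lambda,\eta)$ be a triple. The motive $x(V)\otimes_Fh^1(A_*)$ has weight one. On its $(u,\tau_0)$-component, the operator $\Phi$ is $p^eb_x\sigma$. The elementary divisors of $\Phi\Lambda\subset\Lambda$ are the $p^{e+i}$, for $i$ a weight of $\mu$. Therefore
$$\Lambda^j=p^j\Lambda+\Phi\Lambda\qquad(0\le j\le f)$$
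is a chain of type (3.1). It is the only one: the $j$-th member of any such chain contains this lattice and has the same colength.

In particular, the slopes of the motive lie in $[0,1]$. By (M2), it is $h^1(A)$ for an abelian variety $A$ with $E$-action. The tensor $x(s_1)$ and the polarization of $A_*$ define a symmetric quasi-isogeny $\lambda\colon A\to A^\vee$.

We check that $\lambda$ is a polarization. Choose a polarization $\lambda_0$ compatible with $E$ (see [Ko92, §9]), and write $\lambda=\lambda_0\alpha$. Both $\lambda$ and $\lambda_0$ give positive definite forms on the real realization of $\mathsf N(A)$, the first because $x$ is positive and the second by (M3). So the Rosati-symmetric element $\alpha$ has positive eigenvalues, and $\lambda$ is a polarization.

The chain now determines $A$ up to prime-to-$p$ isogeny, and $(A,\eta)\in\Sigma$. The two constructions are mutually inverse. ∎

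### 4.3. Main result

Call a compact open subgroup $K\subset G(\mathbb A^p)$ *small* if it lies in a neat $K'$. We only consider small levels.

**Theorem 4.3.** *The set $\Sigma$ is the set of $k$-points of a reduced, locally closed subscheme $S_\mu\subset\mathscr S_\infty$, stable under $G(\mathbb A^p)$. Moreover:*

1. *Each $S_{\mu,K}=S_\mu/K$ is a quasi-projective variety, and $S_\mu\to S_{\mu,K}$ is a pro-étale $K$-torsor.*
2. *The tower descends equivariantly to $\mathbb F_q$, so that Frobenius acts by $b_x\sigma$ in Proposition 4.2.*
3. *Over $k$, there is a surjective morphism from the perfection of $S_{\mu,K}$ to $\mathcal G_{\mathbb F_q}\text{-}\mathrm{Zip}^{\mu^{-1}}$.*

*Proof.* Fix a neat $K'$. For (1), it suffices to treat $K=K'\cap G(\mathbb A^p)$. By Corollary 3.2, the tensors $t_i$ at a point of $\Sigma$ are quasi-homomorphisms $A^{[m_i]}\to A_*^{[m_i]}$.

Their denominators are bounded on $\Sigma$. Away from $p$, this follows from (a) and the compactness of $K'$. At $p$, the $(u,\tau_0)$-component of $t_i$ is integral by (b). So is the $(\bar u,\tau_0)$-component, because $t_1$ is perfect and hence $\iota$ takes $\Lambda(A)$ to its dual. The other components are obtained from these by at most $f$ applications of $\varphi$. Finally, the isogeny of crystals in Corollary 3.2 has bounded denominators. So there is an integer $n_0\ge1$ such that all $n_0t_i$ are homomorphisms.

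The Rosati norm of $t_i$ is constant on $\Sigma$, since it can be computed from $s_i$. Let $H\to\mathscr S_{K'}$ classify families of $E$-linear homomorphisms $n_0t_i$ with these norms. It is finite and unramified, by boundedness, rigidity and the Néron mapping property (compare [KR, §2]).

The $K'$-orbit of the étale realization $\eta^{-1}(t)$ is constant on each connected component of $H$. Let $H_0$ be the union of the components on which it is the orbit of $s$. Over $H_0$, the $\eta$ with $\eta(s)=t$ form a pro-étale $K$-torsor $H_\infty$, which is closed in $H_0\times_{\mathscr S_{K'}}\mathscr S_\infty$. The map $H_\infty\to\mathscr S_\infty$ is finite and unramified. It is injective on geometric points, because a homomorphism is determined by its étale realization. So it is a closed immersion.

Condition (b) is locally closed on $H_0$. Indeed, let $\operatorname{Spec}R$ be an affine open subset of the perfection of $H_0$. Then $\Lambda(A)$ is a projective $W(R)$-module, and $t_i\in\Lambda(A)^{\otimes m_i}[1/p]$. Integrality of $t$ is a closed condition. By (B), lying in the orbit of $s$ is then given by equations in $W(R)$ and an open condition modulo $p$. On the resulting locus we have a $\mathcal G$-torsor over the Witt vectors, and the relative position of its Frobenius is semicontinuous (see [Zh, §1]).

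Let $S_{\mu,K}\subset H_0$ be the reduced subscheme defined by (b), and let $S_\mu$ be its preimage in $H_\infty$. Then $S_\mu(k)=\Sigma$. The scheme $\mathscr S_\infty$ is integral over a variety, so its reduced locally closed subschemes are determined by their $k$-points. Thus $S_\mu$ is independent of $K'$ and stable under $G(\mathbb A^p)$. This proves (1).

For (2), put $\pi_*=\varpi^e\bar\varpi^{f-e}$. It is a unit away from $p$, and $\pi_*\bar\pi_*=q$. Let the geometric Frobenius of $\mathbb F_q$ act through $\pi_*$ on the étale cohomology $H^1(A_*)$. This defines the moduli problem $\mathscr S_\infty$ over $\mathbb F_q$.

Its Frobenius takes $(A,\eta)$ to a pair $(A^{(q)},\eta')$. Divide the relative Frobenius $A\to A^{(q)}$ by $\pi_*$. The resulting quasi-isogeny preserves the polarizations and takes $\eta'$ to $\eta$. Since $\pi_*$ has valuation $e$ at $u$, it takes $\Lambda(A^{(q)})$ to $p^{-e}\Phi\Lambda(A)$. So Frobenius permutes $\Sigma$, acting by $b_x\sigma$, and $S_\mu$ descends.

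For (3), write the Frobenius of the $\mathcal G$-torsor étale locally as $k_1\mu(p)k_2\sigma$, with $k_1,k_2\in\mathcal G(W(R))$. The reduction of $k_2\sigma(k_1)$ is well defined up to the action of the zip group of $\mu^{-1}$, in the conventions of [IK, §2.2]. This defines the morphism.

For surjectivity, it suffices to show that each $b\in G(\breve F)$ is $\sigma$-conjugate to some $b_x$. By [Ko85, 5.3 and 6.2], we may assume $b\in T(\breve F)$ for a maximal torus $T$ of $G_{F_\mathfrak p}$. By weak approximation, we may assume that $T$ is defined over $F$. Take $\theta$ as in Lemma 2.3 and $x=\mathbf 1*\theta$. Then $b_x$ and $b$ have the same Newton point. They are $\sigma$-conjugate because $G$ is simply connected. ∎

## 5. The trace of Frobenius

### 5.1. Statement

Let $\ell\ne p$, and let $\xi$ be an algebraic representation of $\operatorname{Res}_{F/\mathbb Q}G$ over $\overline{\mathbb Q}_\ell\simeq\mathbb C$. It defines an equivariant local system on the tower. Write $H_c^*(S_\mu,\xi)$ for the alternating sum of the admissible representations $\varinjlim_KH_c^i(S_{\mu,K}\otimes k,\xi)$, and $\mathrm{Fr}$ for the geometric Frobenius. The space $\mathcal A_\xi$ consists of the functions $\psi\colon G(F)\backslash G(\mathbb A)\to\xi$ that are smooth for the action $(g\psi)(y)=\xi(g_\ell)\psi(yg)$.

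Fix a finite place $v\ne\mathfrak p$. Let $\mathfrak f$ run over the facets of an alcove in the building of $G(F_v)$, with stabilizers $K_\mathfrak f$. Put
$$h_v^{\mathrm{EP}}=\sum_\mathfrak f(-1)^{\dim\mathfrak f}\frac{1_{K_\mathfrak f}}{\operatorname{vol}K_\mathfrak f},\qquad\mathrm{EP}_v(\Pi)=\sum_\mathfrak f(-1)^{\dim\mathfrak f}\,\Pi^{K_\mathfrak f}.$$
For a representation of $G(F_v)$ alone, we regard $\mathrm{EP}_v$ as an integer.

Let $F_{(n)}=\breve F^{\sigma^n}$, with ring of integers $\mathcal O_{(n)}$. Let $\phi_{\mu,n}$ be the characteristic function of $\mathcal G(\mathcal O_{(n)})\mu(p)\mathcal G(\mathcal O_{(n)})$. Write $\mathrm{BC}$ for the base change homomorphism from the spherical Hecke algebra of $G(F_{(n)})$ to that of $G(F_\mathfrak p)$. Hyperspecial subgroups have volume one.

**Theorem 5.1.** *Let $h=h^v\otimes h_v^{\mathrm{EP}}$, with $h^v\in C_c^\infty(G(\mathbb A^{p,v}))$. For all large $n$,*
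$$\operatorname{Tr}\bigl(\mathrm{Fr}^n\times h\mid H_c^*(S_\mu,\xi)\bigr)=\operatorname{Tr}\bigl(h\otimes\mathrm{BC}(\phi_{\mu,n})\mid\mathcal A_\xi\bigr).$$

Suppose that $\mathcal G$ is split. For dominant $\lambda\le\mu$, let $P_{\lambda,\mu}(t)=\sum_ja_{\lambda,j}t^j$ be the Kazhdan–Lusztig polynomial giving the stalk at $\lambda$ of the Satake sheaf of $\mu$. Assumption 4.1 also holds for $\lambda$. Put
$$IH_\mu=\sum_{\lambda\le\mu}\sum_ja_{\lambda,j}\,H_c^*(S_\lambda,\xi)(-j).$$

**Corollary 5.2.** *The identity of Theorem 2 holds.*

*Proof.* By the Lusztig–Kato formula [Gr98, §4], the Satake transform of $\sum_\lambda P_{\lambda,\mu}(q^n)\phi_{\lambda,n}$ is $q^{n\langle\rho,\mu\rangle}\operatorname{Tr}r_\mu$. The base change of this function therefore has trace $q^{n\langle\rho,\mu\rangle}\operatorname{Tr}r_\mu(s_\pi^n)$ on $\pi_\mathfrak p$.

By Theorem 5.1, the traces of $\mathrm{Fr}^n\times h^v$ on the two sides agree for large $n$. Both are finite linear combinations of functions $n\mapsto\alpha^n$ with $\alpha\neq0$, so they agree for all $n$. We conclude by the linear independence of characters. ∎

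### 5.2. Admissible pairs

Fix $n\geq 1$. An *admissible pair* $(x,\epsilon)$ consists of a positive $G$-motive $x$ and an element $\epsilon\in I_x(F)$ with $\nu_\epsilon=n\nu_x$. Equivalently, $\epsilon^{-1}\Phi^n$ has slope zero. Let $I_{x,\epsilon}$ be the centralizer of $\epsilon$ in $I_x$.

By Lemma 2.2, $Z_x$ lies in the Zariski closure of $\epsilon^{\mathbb Z}$. Hence, in every realization, $I_{x,\epsilon}$ is the full centralizer of $\epsilon$ in $G$. It is connected, because $G$ is simply connected.

Simple connectedness also lets us trivialize $\omega_\mathfrak p\circ x$ so that $\epsilon^{-1}\Phi^n=\sigma^n$. Then $\Phi=\delta\sigma$ with $\delta\in G(F_{(n)})$, and
$$\epsilon=N\delta:=\delta\sigma(\delta)\cdots\sigma^{n-1}(\delta).$$
The element $\delta$ is well defined up to $\sigma$-conjugacy in $G(F_{(n)})$, and its twisted centralizer is $I_{x,\epsilon}\otimes F_\mathfrak p$.

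**Lemma 5.3.** *For any $h\in C_c^\infty(G(\mathbb A^p))$ and all large $n$, the trace of $\mathrm{Fr}^n\times h$ on $H_c^*(S_\mu,\xi)$ equals*
$$\sum_{(x,\epsilon)}\operatorname{vol}\bigl(I_{x,\epsilon}(F)\backslash I_{x,\epsilon}(\mathbb A)\bigr)\operatorname{Tr}\xi(\epsilon)\,O_\epsilon(h)\,TO_\delta(\phi_{\mu,n}).\tag{5.1}$$
*The sum runs over the isomorphism classes of admissible pairs, and $O$, $TO$ denote orbital and twisted orbital integrals.*

*Proof.* We may assume $h=1_{KgK}/\operatorname{vol}K$. For large $n$, the trace is the sum of the naive local terms at the fixed points [Fu]. These are the classes of $y\in S_\mu(k)$ modulo $K\cap gKg^{-1}$ such that $\mathrm{Fr}^n(y)g\in yK$.

Write $y=(x,\Lambda,\eta)$. The condition says that there is an $\epsilon\in I_x(F)$ with
$$\Phi^n\Lambda=\epsilon\Lambda\quad\text{and}\quad\eta^{-1}\epsilon\eta\in gK.$$
This $\epsilon$ is unique because $K$ is small, and the local term is $\operatorname{Tr}\xi(\epsilon)$. The first equation implies that $(x,\epsilon)$ is admissible. By Lang's theorem, its solutions in $X_\mu(\delta)$ are the $g_1\in G(F_{(n)})/\mathcal G(\mathcal O_{(n)})$ with $\phi_{\mu,n}(g_1^{-1}\delta\sigma(g_1))=1$. Counting the solutions $(\Lambda,\eta)$ modulo the free action of $I_{x,\epsilon}(F)$ gives (5.1). ∎

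The traces of $\epsilon$ on the motives $x(V')$, for $V'\in\operatorname{Rep}(G)$, lie in $F$. So $\epsilon$ defines a semisimple conjugacy class $c\in(G/\!/G)(F)$. We say that $(x,\epsilon)$ *lies over* $c$.

**Lemma 5.4.** *There is an admissible pair over $c$ if and only if $c$ contains an element $\gamma\in G(F)$ that is geometrically conjugate to $N\delta$ for some $\delta\in G(F_{(n)})$.*

*Proof.* Let $(x,\epsilon)$ be admissible. Choose a maximal $F$-torus $T\subset I_{x,\epsilon}$. It contains $\epsilon$ and $Z_x$. The crystalline realization gives an embedding $i\colon T_{\breve F}\to G_{\breve F}$ onto a maximal torus, with $i=\operatorname{Int}(b_x)\circ\sigma(i)$. Thus the conjugacy class of $i$ is defined over $F_\mathfrak p$.

Since $G_{F_\mathfrak p}$ is quasi-split, this class contains an embedding defined over $F_\mathfrak p$ [Ko82, Corollary 2.2]. That embedding is conjugate to $i$ over $\breve F$. After changing the trivialization, we may therefore assume $\sigma(i)=i$, so that $b_x\in T(\breve F)$.

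Lemma 2.3 now gives a positive $T$-motive $\theta$ with $\nu_\theta=\nu_x$. By Lemma 2.2, $x*\theta^{-1}\simeq\mathbf 1$. This isomorphism takes $\epsilon$ to an element $\gamma\in G(F)$ of the class $c$, and $\gamma$ is geometrically conjugate to $N\delta$.

Conversely, let $\gamma$ and $\delta$ be given. Since $G_\gamma$ is connected, $\gamma=g(N\delta)g^{-1}$ for some $g\in G(\breve F)$. Put $b=g\delta\sigma(g)^{-1}$. Then $b\sigma$ commutes with $\gamma$, so $b\in G_\gamma(\breve F)$. Moreover, $\gamma^{-1}(b\sigma)^n=g\sigma^ng^{-1}$. Hence the Newton cocharacter of $b\sigma$ is $\frac1n\nu_\gamma$, which is central in $G_\gamma$.

Choose a maximal $F$-torus $T\subset G_\gamma$ that is elliptic at $\mathfrak p$. By [Ko85, 5.3], the basic element $b$ is $\sigma$-conjugate in $G_\gamma$ to an element of $T(\breve F)$. With $\theta$ as in Lemma 2.3, the pair $(\mathbf 1*\theta,\gamma)$ is admissible. ∎

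For an $F$-group $I$, let $H^1(F,I)_+$ be the set of classes that are trivial at all real places.

**Lemma 5.5.** *If $(x,\epsilon)$ lies over $c$, twisting identifies $H^1(F,I_{x,\epsilon})_+$ with the set of isomorphism classes of admissible pairs over $c$. If $\gamma\in G(F)$ lies in $c$, twisting identifies $H^1(F,G_\gamma)_+$ with the set of $G(F)$-conjugacy classes in $c$. If both exist, $I_{x,\epsilon}$ is an inner form of $G_\gamma$.*

*Proof.* Let $(x',\epsilon')$ be another admissible pair over $c$, and let $\omega$ be a fiber functor over $\overline F$. Choose an isomorphism $\omega\circ x\simeq\omega\circ x'$ taking $\epsilon$ to $\epsilon'$. It identifies the Zariski closures of $\epsilon^{\mathbb Z}$ and $\epsilon'^{\mathbb Z}$. This identification is defined over $F$, since it matches dense groups of rational points.

The Frobenius elements $\pi_r$ and $\pi'_r$ lie in these closures. By admissibility, they have the same valuations at $\mathfrak p$. By Kronecker's theorem, they correspond for sufficiently divisible $r$. By (M1), the two pairs are thus isomorphic over $\overline F$, so one is a twist of the other. Every twist satisfies the condition on Newton cocharacters. By (2.1), a twist is positive exactly when its class is trivial at the real places.

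The second assertion follows from the Hasse principle for $G$ and (2.1). For the third, note that the identification of $I_{x,\epsilon}$ with $G_\gamma$ over $\overline F$ is canonical up to conjugation by $G_\gamma(\overline F)$. ∎

### 5.3. Proof of Theorem 5.1

Since $G(F)\backslash G(\mathbb A)$ is compact, the right-hand side of Theorem 5.1 equals
$$\sum_\gamma\operatorname{vol}\bigl(G_\gamma(F)\backslash G_\gamma(\mathbb A)\bigr)\operatorname{Tr}\xi(\gamma)\,O_\gamma(h)\,O_\gamma(\mathrm{BC}(\phi_{\mu,n})),\tag{5.2}$$
where $\gamma$ runs over the conjugacy classes of $G(F)$. We may assume $h=\bigotimes h_w$. We compare the contributions of a class $c$ to (5.1) and (5.2).

Let $I$ be one of the centralizers attached to $c$. Use compatible Haar measures on all its local inner forms, and write $e(\cdot)$ for the Kottwitz sign. We need four known results.

- **(i)** Inner forms have the same Tamagawa number [Ko88]. Hence all the volumes attached to $c$ in (5.1) and (5.2) are equal.
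- **(ii)** The orbital integral of $h_v^{\mathrm{EP}}$ vanishes unless the center of $I$ is anisotropic at $v$. In that case it equals $e(I_{F_v})$ times a constant depending only on $c$ [Ko88, Theorems 1 and 2].
- **(iii)** The image of $H^1(F,I)$ in $\bigoplus_wH^1(F_w,I)$ is the kernel of the natural map to $(\pi_1(I)_\Gamma)_{\mathrm{tors}}$, where $\Gamma$ is the absolute Galois group. Each nonempty fiber has cardinality $|\ker^1(F,I)|$, which is invariant under inner twisting. Moreover, $H^1(F_v,I)=(\pi_1(I)_{\Gamma_v})_{\mathrm{tors}}$. See [Ko86, §§1–2] and [Ko84, §4].
- **(iv)** For semisimple $\gamma$, the stable orbital integral $SO_\gamma(\mathrm{BC}(\phi_{\mu,n}))$ equals the stable twisted orbital integral $STO_\delta(\phi_{\mu,n})$ if $\gamma$ is a norm of $\delta$. It vanishes if $\gamma$ is not a norm. This is the base change fundamental lemma ([Cl, §7], [La]).

By (ii), we may assume that the center of $I$ is anisotropic at $v$. Then $\pi_1(I)_{\Gamma_v}$ is finite and surjects onto $\pi_1(I)_\Gamma$. By (iii), the map
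$$H^1(F,I)\longrightarrow\bigoplus_{w\ne v}H^1(F_w,I)$$
is surjective, and all its fibers have the same cardinality, which depends only on $c$.

By Lemma 5.5, each nonempty contribution is a sum over $a\in H^1(F,I)_+$. The product formula for signs [Ko83] replaces the sign at $v$ of the twist $I_a$ by the product of its signs at all other places. The signs at infinity are those of the compact forms. The contribution of $c$ is therefore
$$C(c)\prod_{w\nmid\infty,\ w\ne v}\ \sum_{a_w\in H^1(F_w,I)}e(I_{a_w})\,O_{a_w},$$
with the same constant $C(c)$ for (5.1) and (5.2). Here $O_{a_w}$ is the local orbital or twisted orbital integral of the class twisted by $a_w$.

The first cohomology of $G$ vanishes over each of these fields $F_w$ and over $F_{(n)}$. So each local sum runs exactly over a stable class. For $w\ne\mathfrak p$, it is the stable orbital integral of $h_w$ at $c$, on both sides. At $\mathfrak p$, it is $STO_\delta(\phi_{\mu,n})$ for (5.1) and $SO_\gamma(\mathrm{BC}(\phi_{\mu,n}))$ for (5.2).

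If an admissible pair lies over $c$, then $\gamma$ exists by Lemma 5.4, and the contributions agree by (iv). Otherwise, by Lemma 5.4, either $c$ does not meet $G(F)$ or its rational elements are not norms. Both contributions then vanish. ∎

## 6. The $\mu$-ordinary locus

Let $S_\mu^{\mathrm{ord}}\subset S_\mu$ be the locus where the Newton point is $\mu$. It is open, by Mazur's inequality and semicontinuity [RR]. It is stable under Frobenius and under $G(\mathbb A^p)$.

Put $z=\mu(p)$ and $d=\langle2\rho,\mu\rangle$. Let $J\subset\mathcal G(\mathcal O)$ be the preimage of the parabolic subgroup of $\mathcal G(\mathbb F_q)$ defined by $\mu$. The element $z$ acts by right translation on
$$Y=G(F)\backslash G(\mathbb A)/L(\mathcal O).$$
Let $Y^{\mathrm{per}}$ be the set of points whose image in $Y/K$ has a finite $z$-orbit. The proof below shows that it does not depend on $K$. Let $N$ be the order of the automorphism group of the root system of $G$.

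**Theorem 6.1.** *Assume that $\mu$ is divisible by $N$. There is a $G(\mathbb A^p)$-equivariant bijection $S_\mu^{\mathrm{ord}}(k)\simeq Y^{\mathrm{per}}$ taking Frobenius to $z$. For every $n\ge1$,*
$$\#S_{\mu,K}^{\mathrm{ord}}(\mathbb F_{q^n})=\operatorname{Tr}\bigl(U_\mu^n\mid\mathcal A^{JK}\bigr),$$
*and $S^{\mathrm{ord}}_{\mu,K}$ has dimension $d$.*

*Proof.* Call a $G(F_\mathfrak p)$-conjugate $\nu$ of $\mu$ *special* if it factors through an $F$-torus of $G$. Let $Z_\nu$ be the smallest such torus, and let $I_\nu$ be its centralizer. By minimality, the stabilizer of $\nu$ in $G(F)$ is $I_\nu(F)$.

We first show that $g\in G(\mathbb A)$ defines a point of $Y^{\mathrm{per}}$ if and only if $\nu=g_\mathfrak p\mu g_\mathfrak p^{-1}$ is special. If $gz^n\in\gamma gL(\mathcal O)K$ with $\gamma\in G(F)$ and $n\geq 1$, then $\nu_\gamma=n\nu$. So $\nu$ is special.

Conversely, suppose that $\nu$ is special. The subgroup $Z_\nu(\mathbb A)\cap gL(\mathcal O)Kg^{-1}$ is open in $Z_\nu(\mathbb A)$, and $Z_\nu(F)\backslash Z_\nu(\mathbb A)$ is compact. Hence a positive power of $\nu(p)$ lies in $Z_\nu(F)\cdot gL(\mathcal O)Kg^{-1}$, and $g$ is periodic.

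Writing $\nu=g_\nu\mu g_\nu^{-1}$, we obtain
$$Y^{\mathrm{per}}=\bigsqcup_\nu I_\nu(F)\backslash\bigl(g_\nu L(F_\mathfrak p)/L(\mathcal O)\times G(\mathbb A^p)\bigr),\tag{6.1}$$
where $\nu$ runs over the $G(F)$-conjugacy classes of special cocharacters.

We now match (6.1) with Proposition 4.2. Let $(Z,\nu)$ be either $(Z_\nu,\nu)$, or $(Z_x,\nu_x)$ for a positive $G$-motive $x$ with Newton point $\mu$. In both cases $\nu/N\in X_*(Z)$. Also, $Z$ lies in a torus on whose characters the Galois group acts by automorphisms of the root system. So $N$ annihilates $H^1(F,Z)$ and every $H^1(F_w,Z)$.

By Lemma 2.3, choose a positive $Z$-motive $\theta_0$ with Newton cocharacter $\nu/N$, and put $\theta=\theta_0^N$. By Lemma 2.2, two choices of $\theta_0$ differ by an element of $H^1(F,Z)$. Thus the isomorphism class of $\theta$ depends only on $(Z,\nu)$.

The étale realization of $\theta$ is trivial. The crystalline realization of $\theta_0$ differs from $(\nu/N)(p)\sigma$ by an element of $H^1(F_\mathfrak p,Z)$. Hence that of $\theta$ is isomorphic to $\nu(p)\sigma$.

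To a special $\nu$, attach $x_\nu=\mathbf 1*\theta$. By Lemma 2.2, $Z_{x_\nu}=Z_\nu$, and so $I_{x_\nu}=I_\nu$. Conversely, for a positive $x$ with Newton point $\mu$, Lemma 2.2 gives an isomorphism $x*\theta^{-1}\simeq\mathbf 1$, unique up to $G(F)$. It takes $\nu_x$ to a cocharacter of $G_{F_\mathfrak p}$ that factors through an $F$-torus and is geometrically conjugate to $\mu$. Rational cocharacters that are geometrically conjugate are rationally conjugate, so this cocharacter is special. The two constructions are mutually inverse.

The realizations of $x_\nu$ can thus be trivialized $I_\nu$-equivariantly, with $b_{x_\nu}=\nu(p)$. The Hodge–Newton decomposition [Ko03, Theorem 4.1] identifies $X_\mu(z)$ with the corresponding set for $L$, which is $L(F_\mathfrak p)/L(\mathcal O)$. Therefore
$$X_\mu(\nu(p))=g_\nu L(F_\mathfrak p)/L(\mathcal O),$$
and $\nu(p)\sigma$ acts on it by right translation by $z$. Comparing Proposition 4.2 with (6.1) gives the bijection.

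It remains to count the fixed points of $z^n$. We claim that conjugation defines a bijection
$$J\times^{L(\mathcal O)}z^nL(\mathcal O)\longrightarrow Jz^nJ.\tag{6.2}$$
An element conjugating one member of $z^nL(\mathcal O)$ to another preserves the grading by valuations of eigenvalues, which is $n\mu$. It therefore lies in $L$, so (6.2) is injective.

The Jacobian of (6.2) at $y\in z^nL(\mathcal O)$ is
$$\bigl|\det\bigl(1-\operatorname{Ad}y\mid\operatorname{Lie}G/\operatorname{Lie}L\bigr)\bigr|=q^{nd}=[Jz^nJ:J].$$
The image is thus a compact open subset of full measure, which proves the claim.

Since $K$ is small, the fixed points of $z^n$ on $Y/K$ are the $G(F)$-orbits of pairs $(\gamma,gL(\mathcal O)K)$ with $\gamma\in G(F)$ and $g^{-1}\gamma g\in z^nL(\mathcal O)K$. By (6.2), they correspond to the orbits of pairs $(\gamma,gJK)$ with $g^{-1}\gamma g\in Jz^nJK$. Their number is the trace of $[Jz^nJ]=U_\mu^n$.

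Finally, $U_\mu$ is a sum over $q^d$ cosets, so its spectral radius is $q^d$, attained on the constant functions. The Lang–Weil estimates give the dimension. ∎

## 7. Examples

### 7.1. The group $E_8$

Let $G$ be the totally definite form of $E_8$, and let $\mu$ be the highest coroot. Take $V=\operatorname{Lie}G$, with the tensors given by minus the Killing form and by the Lie bracket. Then $m=3$ and $e=2$, so Assumption 4.1 holds for almost all inert $p$ when $[F:\mathbb Q]\ge12$. The tower $S_\mu$ parametrizes abelian varieties $A$ whose motive $\mathsf N(A)$ carries a Lie bracket of type $E_8$.

Here $\langle\rho,\mu\rangle=29$ and $P_{0,\mu}(t)=\sum_it^{i-1}$, where $i$ runs over the exponents $1,7,11,13,17,19,23,29$. For a sufficiently small $K^v\subset G(\mathbb A^{p,v})$ and every $n\geq 1$, Theorem 2 gives
$$\sum_\mathfrak f(-1)^{\dim\mathfrak f}\,\#S_{\mu,K^vK_\mathfrak f}(\mathbb F_{q^n})=\sum_\pi m(\pi)\dim(\pi^{p,v})^{K^v}\Bigl(q^{29n}\operatorname{Tr}\operatorname{Ad}(s_\pi^n)-P_{0,\mu}(q^n)\Bigr).$$
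The sum runs over the trivial representation and the constituents of $\mathcal A$ that are Steinberg at $v$ and unramified at $\mathfrak p$.

### 7.2. Definite quaternion algebras

Let $G$ be the norm one group of a totally definite quaternion algebra over $F$, and let $\mu$ be twice the coroot. Then $N=2$, and $\mu(p)$ translates the Bruhat–Tits tree by $4$. Under Assumption 4.1, Theorem 3 says that $\#S^{\mathrm{ord}}_{\mu,K}(\mathbb F_{q^n})$ is the number of closed geodesics of length $4n$ in the arithmetic graph of level $K$, based at a vertex of a fixed type. These are the numbers that define Ihara's zeta function of the graph.
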